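# Monodromy of hypersurfaces in the smooth mapping class group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth hypersurface section of degree at least 3 and complex dimension $n\ge3$ in a simply connected projective manifold $Y$. We determine which diffeomorphisms of $X$ arise as monodromy. For $n$ odd they are exactly those induced by smooth isotopies of $Y$. For $n$ even they form a subgroup of index two in that group. For $Y=\mathbb P^{n+1}$ we describe the monodromy group as an extension of an arithmetic group by a finite group, and answer a question of Hain about its index.

## 1. Introduction

Let $Y$ be a smooth simply connected complex projective variety of dimension $n+1$, with a fixed projective embedding. Let $\mathcal L=\mathcal O_Y(d)$, and let $X\subset Y$ be a smooth divisor cut out by a section $s$ of $\mathcal L$. Loops of smooth divisors in $|\mathcal L|$ give a subgroup
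$$\mathrm{Mon}\le\Gamma:=\pi_0\mathrm{Diff}^+(X).$$
The problem is to identify this subgroup.

### Previous results

- For $Y=\mathbb P^{n+1}$, Beauville [Be] determined the action of Mon on homology, using work of Ebeling [Eb] and Janssen [Ja].
- For $n=1$ the problem goes back to a question of Donaldson. Salter [Sa] treated toric surfaces, and Banerjee–Salter [BS] treated sufficiently ample systems on all simply connected surfaces.
- For $Y=\mathbb P^4$, Randal-Williams [RW] determined Mon, using Kreck and Su's computation of $\Gamma$ [KS]. Chen [Ch] deduced that in this case Mon consists of the classes that extend over $\mathbb P^4$.
- For $Y=\mathbb P^{n+1}$ and $d\ge3$, Hain [Ha] showed that Mon has infinite index in $\Gamma$ when $n\equiv3\pmod4$. He asked what happens for other $n$.

I know of no earlier determination of Mon for $n\ge4$ and $d\geq 3$, or for threefolds in a general $Y$.

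### New results

**Throughout, $n\ge3$ and $d\ge3$.**

Let $\mathrm{Amb}\le\Gamma$ consist of the classes $\Phi_1|_X$, where $\Phi_t$ is a smooth isotopy of $Y$ with $\Phi_0=\mathrm{id}$ and $\Phi_1(X)=X$.

A *structure* on a manifold $W$ is a map $\ell:W\to Y$ together with a stable isomorphism of real bundles $TW\oplus\ell^*\mathcal L\cong\ell^*TY$. The divisor $X$ has a canonical structure. Let
$$X_\phi=X\times[0,1]/(x,1)\sim(\phi x,0)$$
be the mapping torus of $\phi$. A *filling* of $\phi$ is a compact connected manifold $W$ with $\partial W=X_\phi$, with a structure that restricts to the canonical one on the fibre $X=X\times0$. Let $\mathrm{Fill}\subset\Gamma$ be the set of classes that have a filling.

Let $\lambda$ be the intersection form on $H_n(X)$, multiplied by $(-1)^{n/2}$ if $n$ is even. For $n$ even, the *spinor norm* $\mathrm{sp}(\phi)=\pm1$ records whether $\phi$ preserves the orientation of the maximal negative definite subspaces of $H_n(X;\mathbb R)$. The reflection in $v$ has spinor norm equal to the sign of $\lambda(v,v)$.

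**Theorem A.** *We have $\mathrm{Amb}=\mathrm{Fill}$. If $n$ is odd, this group equals $\mathrm{Mon}$. If $n$ is even, $\mathrm{Mon}$ is the kernel of $\mathrm{sp}$ on this group and has index exactly two in it.*

A homotopy $(2n+1)$-sphere $\Sigma$ corresponds to a diffeomorphism of a $2n$-disc, and hence to a central element $\phi_\Sigma\in\Gamma$. Let $bP_X\le\Gamma$ be the image of the finite cyclic group $bP_{2n+2}$ of homotopy spheres that bound parallelisable manifolds [KM].

**Theorem B.** *Let $Y=\mathbb P^{n+1}$.*

*(i) Let $n$ be odd. The form $\lambda$ on $\pi_n(X)\cong H_n(X)\oplus\mathbb Z/d$ has a unique quadratic refinement $q$ equal to $1$ on vanishing cycles. There is a central extension*
$$1\to bP_X\to\mathrm{Mon}\to\mathrm{Aut}(\pi_nX,\lambda,q)\to1,$$
*where automorphisms are required to fix the torsion subgroup pointwise. If $n\equiv1\pmod 4$ and $d\equiv\pm1\pmod8$, then $bP_X\ne1$.*

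*(ii) Let $n$ be even and $K=\ker(H_nX\to H_nY)$. The kernel $I$ of $\mathrm{Mon}\to\mathrm{Aut}\,H_n(X)$ is finite and is generated by squares of Dehn twists in vanishing cycles. Moreover:*

- *If $n=6$, then $I=1$.*
- *If $n\ne6$ and $d$ is odd, then $I\cong K/2K$, and these Dehn twists have order $4$.*
- *If $n\ne6$ and $d$ is even, then $|bP_X|\le2$, and $I/bP_X$ is either $K/2K$ or its quotient by the radical of $\lambda$ mod $2$. This radical has order two.*

**Corollary C.** *For $Y=\mathbb P^{n+1}$, the group $\mathrm{Mon}$ has finite index in $\Gamma$ if and only if $n\not\equiv3\pmod4$.*

The "only if" in Corollary C is Hain's theorem. For $Y=\mathbb P^4$, Theorems A and B recover the results of [RW] and [Ch], without using [KS]. We do not compute the order of $bP_X$ in general, nor decide the alternative in the last case of B(ii).

### Method

Kupers and Randal-Williams [KR] analyse the stabiliser of a framing of $W_{g,1}$ in three steps. The framing defines a quadratic form, which cuts out an arithmetic group. Homotopy spheres and, for $n$ even, a copy of $H_n\otimes\mathbb Z/2$ account for the part acting trivially on homology. The remaining abelian information is read from the bordism class of the framed mapping torus.

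We apply this idea to the structure $TY-\mathcal L$, as [RW] does for $\mathbb P^4$. Both papers start from a known mapping class group, which is not available here. Instead we do surgery directly on a filling, in the spirit of Kreck [Kr] and Quinn [Qu]. A filling has a Seifert form, which defines an isometry (§3). If that isometry is trivial, surgery shows that $\phi$ is a monodromy (§4). The isometry can be cancelled by Dehn twists, up to its spinor norm (§5).

## 2. Vanishing cycles

Put $\epsilon=(-1)^n$. A *quadratic module* is a finitely generated abelian group with an $\epsilon$-symmetric form $\lambda$ and a function $q$ to $\mathbb Z/(1-\epsilon)$ satisfying
$$q(x+y)=q(x)+q(y)+\lambda(x,y).$$
For $n$ even we require $q(x)=\lambda(x,x)/2$. Isometries preserve both $\lambda$ and $q$. We write $\mathrm{Aut}^+$ for the isometries of spinor norm one if $n$ is even, and for all isometries if $n$ is odd. The map
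$$T_v(x)=x-\lambda(x,v)v$$
is an isometry when $q(v)=1$. The hyperbolic plane $U$ has a basis $e,f$ with $q(e)=q(f)=0$ and $\lambda(f,e)=1$. Let $U'$ be a second copy.

By the Lefschetz theorem, $(Y,X)$ is $n$-connected. So $X$ is simply connected, and
$$K:=H_{n+1}(Y,X)=\pi_{n+1}(Y,X).$$
Pull $\lambda$ back to $K$ along the boundary map $\partial$. For $Y=\mathbb P^{n+1}$ we have $K\cong\pi_n(X)$, and for $n$ even this is the group $K$ of Theorem B.

The singular sections form an irreducible hypersurface in $H^0(Y,\mathcal L)$. A *meridian disc* is a smooth map $\gamma:D^2\to H^0(Y,\mathcal L)$ with $\gamma(1)=s$ that meets this hypersurface once, transversally, in a section with a single node. Its boundary monodromy is a Dehn twist, and its Lefschetz thimble gives classes $\pm\delta\in K$. Let $\Delta$ be the set of all these classes. For $n$ even, $\lambda(\delta,\delta)=2$.

We use two known facts.

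**(V1)** *Mon is generated by these Dehn twists. The set $\Delta$ generates $K$. The group generated by the $T_\delta$, $\delta\in\Delta$, acts transitively on $\Delta/\pm1$.*

This is Lefschetz theory [La], stated for $K$ rather than $\partial K$. For a pencil with base locus $Z$, the quotient of $K$ by the span of the thimbles embeds in $H_{n-1}(X,Z)=0$. A meridian acts on $K$ by $T_\delta^{\pm1}$, because its variation lies in the image of $H_{n+1}(B,B\cap X)\cong H_n(B\cap X)$ for a Milnor ball $B$. All meridians are conjugate up to inversion.

**(V2)** ([Eb], [Ja]; see also [Be].) *Let $M$ be the Milnor lattice of the singularity $E_6$ if $n$ is odd, and of $U_{12}$ if $n$ is even. Give it the quadratic refinement equal to $1$ on vanishing cycles. Then $M$ is nondegenerate and contains $U\perp U'$. Its vanishing cycles are the $v$ with $q(v)=1$ and $\lambda(v,M)=\mathbb Z$. Its monodromy group is the subgroup of $\mathrm{Aut}^+(M)$ acting trivially on $M^\vee/M$.*

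These singularities are defined by the cubic polynomials
$$y_0^2+2y_0y_1^2+y_2^3+y_3^2+\dots+y_n^2,\qquad y_0^2+2y_0y_1^2+y_2^3+y_3^3+y_4^2+\dots+y_n^2.$$
Ratios of linear forms give local coordinates on $Y$, and $d\ge3$, so both singularities occur on members of $|\mathcal L|$. A generic nearby pencil Morsifies the singularity. This gives a homomorphism $M\to K$ that preserves $\lambda$ and sends vanishing cycles into $\Delta$.

## 3. The isometry of a filling

Call a filling *reduced* if $(W,X)$ is $n$-connected. Surgery below the middle dimension [W1, Theorem 1.2] makes $\ell:W\to Y$ $(n+1)$-connected without changing $\partial W$. So every fillable class has a reduced filling.

For a reduced filling put
$$V=H_{n+1}(W,X)=\pi_{n+1}(W,X),\qquad \bar p=\ell_*:V\to K,\qquad \Pi=\ker(\pi_{n+1}W\to\pi_{n+1}Y).$$
By the homotopy sequence of the triple $(Y,W,X)$, every element of $\ker\bar p$ lifts to $\Pi$. The bundle $TW$ is stably trivial on spheres representing elements of $\Pi$.

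### The Seifert form

Orient $W$ so that near $X$ it looks like $X\times D^2$ near $X\times1$, with the mapping torus coordinate $t$ running anticlockwise. Extend translation in $t$ to a flow on $W$. The flow carries $a\in V$ to a class $a^t\in H_{n+1}(W,X_t)$, where $X_t$ is the fibre over $t$.

Split $\partial W$ into two copies of $X\times[0,1]$. Duality gives $H_i(W,X_0)\cong H^{2n+2-i}(W,X_{1/2})$. Hence $H_*(W,X)$ is concentrated in degree $n+1$, the group $V$ is free, and the intersection pairing
$$S(a,b)=\pm\,a^0\cdot b^t\qquad(0<t<1)$$
is unimodular.

As $t$ crosses $0$, the number $a^0\cdot b^t$ jumps by $\partial a\cdot\partial b$, up to a sign depending only on $n$. Also $a^0\cdot b^{-t}=a^t\cdot b^0=-\epsilon\, b^0\cdot a^t$. We can therefore fix the sign of $S$, once and for all, so that
$$S(a,b)+\epsilon S(b,a)=\lambda(\bar pa,\bar pb).\tag{1}$$

The class $b^1$ lies in $V$ and satisfies $\partial b^1=\phi_*\partial b$ in $\pi_n(X)$. Since $b^t=(b^1)^{t-1}$, we have $S(a,b)=-\epsilon S(b^1,a)$. Together with (1) this gives
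$$S(b-b^1,a)=\lambda(\bar pb,\bar pa).\tag{2}$$

### Three constructions

*Products.* Let $W_1,W_2$ be reduced fillings of $\phi_1,\phi_2$. Choose disjoint arcs $I_1,I_2\subset\partial D^2$, in anticlockwise order after the base point $1$. Glue $W_i$ to $X\times D^2$, identifying a neighbourhood of $X$ in $\partial W_i$ with $X\times I_i$. The result $W_1*W_2$ is a reduced filling of $\phi_2\phi_1$, with $V=V_1\oplus V_2$.

The form $S$ restricts to $S_i$ on $V_i$. A chord from $I_2$ to $1$ misses a chord from $I_1$ to a point just after $1$. Hence, using (1),
$$S(a_2,a_1)=0,\qquad S(a_1,a_2)=\lambda(\bar pa_1,\bar pa_2)\qquad(a_i\in V_i).\tag{3}$$

*Mirrors.* Reversing $t$ and the orientation of $W$ gives a filling $\overline W$ of $\phi^{-1}$. Its Seifert form is $\bar S(a,b)=\epsilon S(b,a)$.

*Elementary fillings.* For a meridian disc $\gamma$, the manifold
$$\{(z,y)\in D^2\times Y:\gamma(z)(y)=0\}$$
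is a reduced filling of the Dehn twist. Here $V=\mathbb Za$ is generated by the thimble, and $\bar pa=\delta$. If $n$ is even, then $S(a,a)=1$ by (1), and we take $\gamma$ positively oriented. If $n$ is odd, we pass to the mirror if necessary to get $S(a,a)=1$. For each $\delta\in\Delta$ choose such a filling $W_\delta$, and call its mapping class $\tau_\delta$.

**Lemma 3.1.** *There is a unique quadratic refinement $q$ of $\lambda$ on $K$ with $q|_\Delta=1$. In every reduced filling, $q(\bar pa)\equiv S(a,a)\pmod{1-\epsilon}$.*

*Proof.* For $n$ even this follows from (1) and (V1). Let $n$ be odd. By (1), the function $a\mapsto S(a,a)\bmod 2$ is a quadratic refinement of $\bar p^*\lambda$. An element of $\ker\bar p$ is represented by a sphere with stably trivial normal bundle, so it has even self-intersection. Thus the function descends to $\bar p(V)$.

The functions from two fillings agree where both are defined, since both are restrictions of the function from the product. By (V1), some product of elementary fillings has $\bar p$ onto. This gives existence. Uniqueness holds because $\Delta$ generates $K$. ∎

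### Markings

The group $K$ may have torsion and $\lambda$ may be degenerate, so we enlarge $K$. Fix a surjection $\Lambda\to K$ with $\Lambda$ free of finite rank, and pull back $\lambda$ and $q$. Let $\tilde\Delta$ be the full preimage of $\Delta$.

Embed $\Lambda$ in a unimodular quadratic module $N$ so that $N/\Lambda$ is torsion-free. For example, take $N=\Lambda\oplus\Lambda^\vee$, with $\Lambda^\vee$ isotropic and paired with $\Lambda$ by evaluation. For a subgroup $\Lambda'\subset N$, define the group
$$\mathcal V(\Lambda')=\{g\text{ an isometry of }N:(g-1)N\subset\Lambda'\}.$$
Its elements preserve $\Lambda'$ and fix $(\Lambda')^\perp$ pointwise. Let $G\le\mathcal V(\Lambda)$ be generated by the $T_\delta$ with $\delta\in\tilde\Delta$.

A *marked filling* is a reduced filling with a lift $p:V\to\Lambda$ of $\bar p$. Define $\sigma:N\to V$ and $g:N\to N$ by
$$S(\sigma x,a)=\lambda(x,pa)\quad(a\in V),\qquad gx=x-p\sigma x.\tag{4}$$
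For $\delta\in\tilde\Delta$, we write $W_\delta$ for the elementary filling of its image in $K$, marked by $pa=\delta$. Its mapping class $\tau_\delta$ depends only on that image.

**Proposition 3.2.** *The pairs $(\phi,g)$ arising from marked fillings form a subgroup $\mathcal F\le\Gamma\times\mathcal V(\Lambda)$. It contains $(\tau_\delta,T_\delta)$ for all $\delta\in\tilde\Delta$. Every pair arises from a filling with $p$ onto, and satisfies*
$$\phi_*\partial x=\partial(gx)\in\pi_n(X)\qquad(x\in\Lambda).\tag5$$

*Proof.* By (4) and (1),
$$\lambda(gx,gy)-\lambda(x,y)=-S(\sigma x,\sigma y)-\epsilon S(\sigma y,\sigma x)+\lambda(p\sigma x,p\sigma y)=0.$$
By Lemma 3.1, $q(gx)-q(x)=-S(\sigma x,\sigma x)+q(p\sigma x)=0$. So $g\in\mathcal V(\Lambda)$. For $W_\delta$, formula (4) gives $g=T_\delta$.

For a product, (3) gives
$$\sigma x=\sigma_1x+\sigma_2(g_1x),\tag6$$
and so $g=g_2g_1$. For the mirror, (1) gives $\lambda(gx,pa)=-\epsilon S(a,\sigma x)$. Thus $\bar\sigma(gx)=-\sigma x$ and $\bar g=g^{-1}$. Hence $\mathcal F$ is a group.

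Let $W_0$ be a product of elementary fillings with $p$ onto. Multiplying any marked filling by $W_0*\overline{W_0}$ makes $p$ onto and does not change the pair. Then write $x=pb$. Formula (2) says that $b-b^1=\sigma x$, so $pb^1=gx$. This proves (5). ∎

## 4. Fillings with trivial isometry

**Lemma 4.1.** *Suppose $X_\phi\#\Sigma$ bounds a compact manifold $W$ such that the inclusion of the fibre $X\to W$ is a homotopy equivalence. Then $\phi=\phi_\Sigma^{\pm1}$ in $\Gamma$.*

*Proof.* Relative to the fibre, $X_\phi\#\Sigma$ is the mapping torus of $\psi=\phi\,\phi_\Sigma^{\mp1}$. Regard $W$ as a relative $h$-cobordism between the two halves of this mapping torus. The $h$-cobordism theorem gives a pseudo-isotopy from $\psi$ to the identity. Since $X$ is simply connected of dimension at least six, Cerf's theorem [Ce] gives an isotopy. ∎

In a reduced filling, each element of $\Pi$ is represented by an embedded sphere with stably trivial normal bundle. Such a bundle is a multiple of $TS^{n+1}$. If $n$ is odd, it is trivial when the self-intersection number vanishes. If $n=6$, it is always trivial. In these two cases put $\alpha=0$.

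For even $n\ne6$, the bundle $TS^{n+1}$ has order two, and the normal bundle defines a function $\alpha:\Pi\to\mathbb Z/2$. It can be computed on any generic immersed representative, as the normal bundle plus the number of double points. This is a homotopy invariant: homotopic immersions differ by regular homotopies and Whitney kinks, and a kink changes both terms. Connected sum gives
$$\alpha(x+y)=\alpha(x)+\alpha(y)+x\cdot y.$$

Now let $W$ be a marked filling of $\phi$ with $g=1$. Let $R$ be the smallest direct summand of $V$ containing $\sigma(N)$. By (4) and the nondegeneracy of $N$,
$$R^\perp:=\{a:S(R,a)=0\}=\ker p.$$
Since $p\sigma=0$, we have $R\subset\ker p$. Write $\ker p=R\oplus C$.

**Proposition 4.2.** *Suppose a basis of $R$ has lifts to $\Pi$ on which $\alpha$ vanishes. Choose any lifts to $\Pi$ of a basis of $C$. Then $\phi=\phi_{\partial P}^{\pm1}\in bP_X$, where $P$ is an $n$-connected stably parallelisable manifold bounded by a homotopy sphere. The intersection form of $P$ is $\pm S|_C$, and its basis spheres have the normal bundles of the chosen lifts.*

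*Proof.* Let $l_1,\dots,l_k$ be the basis of $R$. We have $S(R,\ker p)=0$. By the Whitney trick, the lifts of the $l_i$ are represented by disjoint embedded spheres, and these are also disjoint from spheres representing the chosen lifts for $C$. Their normal bundles are trivial. Let $W^\circ$ be the complement of their tubular neighbourhoods, and let $W'$ be the result of surgery on them. Both manifolds are simply connected.

There is an exact sequence
$$0\to H_{n+1}(W^\circ,X)\to V\xrightarrow{\ (l_i\cdot-)\ }\mathbb Z^k\to H_n(W^\circ,X)\to0.$$
The middle map is onto, because $S$ is unimodular and $R$ is a summand. It follows that $H_i(W',X)=0$ for $i\le n$, and that $H_{n+1}(W',X)=R^\perp/R\cong C$. Duality, as in §3, shows that there is no other relative homology and that $S|_C$ is unimodular.

The lifts for $C$ give a map $\bigvee S^{n+1}\to W'$. This map is 1-connected and $\dim W'=2n+2\ge8$. So Wall's embedding theorem [W2] realises it, up to homotopy, by a codimension zero submanifold $P\simeq\bigvee S^{n+1}$ with simply connected boundary. The manifold $P$ is stably parallelisable and has unimodular form, so $\partial P\in bP_{2n+2}$.

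Join $P$ to $\partial W'$ by an arc that avoids $X$. This writes $W'$ as a boundary connected sum $W''\natural P$. Then $W''$ is simply connected, $H_*(W'',X)=0$, and $\partial W''=X_\phi\#(-\partial P)$. Apply Lemma 4.1. ∎

For $n$ even, the two thimbles in $W_\delta*W_\delta$ form a *matching sphere* with class $a_1-a_2$. It is the vanishing sphere of the local model $\sum y_i^2=z^2-c$. So it lies in $\Pi$ and has normal bundle $TS^{n+1}$. By (6), this filling has
$$\sigma x=\lambda(x,\delta)(a_1-a_2).\tag7$$

The next lemma is a form of Brieskorn's examples of exotic spheres; compare [KK] and [KeR].

**Lemma 4.3.** *We have $bP_X\subset\mathrm{Mon}$. For $n$ even, $bP_X$ is generated by $\tau_\delta^4$, for any $\delta$.*

*Proof.* By [KM], $\partial P$ generates $bP_{2n+2}$ if $P$ has signature $\pm8$ ($n$ odd) or Arf invariant one ($n$ even, $n\ne6$). Also $bP_{14}=0$. So for $n=6$, Proposition 4.2 gives $\tau_\delta^2=1$ and there is nothing more to prove.

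Let $n\neq6$ be even, and take the product of four copies of $W_\delta$. The matching spheres $m_i=a_i-a_{i+1}$, $i=1,2,3$, form a basis of $\ker p$. They satisfy $\alpha(m_i)=1$, $S(m_1,m_2)=1$ and $S(m_1,m_3)=0$. Here $R$ is spanned by $m_1+m_3$, on which $\alpha$ vanishes. The complement $C=\langle m_1,m_2\rangle$ has Arf invariant one.

Let $n$ be odd. By (V2), choose $\delta,\delta'\in\tilde\Delta$ with $\lambda(\delta,\delta')=1$. Take the product of six copies of $W_\delta*W_{\delta'}$, with thimbles $a_1,\dots,a_{12}$. Then $g=(T_{\delta'}T_\delta)^6=1$ and $R$ has rank two. The elements $x_i=a_i-a_{i+2}$, $1\le i\le10$, form a basis of $\ker p$. By (3), the nonzero entries of the symmetric matrix of $S$ in this basis are
$$S(x_i,x_i)=2,\qquad S(x_i,x_{i+1})=(-1)^{i+1},\qquad S(x_i,x_{i+2})=-1.$$
Its first eight leading principal minors are $2,3,4,4,4,3,2,1$. So $\langle x_1,\dots,x_8\rangle$ is positive definite and unimodular, and we may take it as $C$. ∎

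Let $I\le\mathrm{Mon}$ be $bP_X$ if $n$ is odd, and the group generated by all $\tau_\delta^2$ if $n$ is even. In §8 we check that this agrees with the notation of Theorem B.

**Proposition 4.4.** *If $(\phi,1)\in\mathcal F$, then $\phi\in I$. If $n$ is even and $\delta_j\in\tilde\Delta$ satisfy $\sum\delta_j\in2\Lambda$, then $\prod\tau_{\delta_j}^2\in bP_X$.*

*Proof.* For $n$ odd or $n=6$ this is Proposition 4.2. Assume $n$ is even and $n\ne6$.

Given a marked filling with $g=1$, call $k\in\Lambda$ a *defect* of it if $\sigma$ lifts to a homomorphism $\hat\sigma:N\to\Pi$ with
$$\alpha(\hat\sigma x)\equiv\lambda(x,k)\pmod2\qquad(x\in N).$$
By (6), defects add under products. By (7), $W_\delta*W_\delta$ has defect $\delta$.

Suppose $p$ is onto. Then $\sigma$ is the surjection $N\to\Lambda^\vee$ followed by an isomorphism $\Lambda^\vee\cong R$. Choose a homomorphic lift $R\to\Pi$. Intersection numbers vanish on $R$, so $\alpha$ is linear on this lift. It is therefore given by evaluation at some $k\in\Lambda$, and a defect exists. If some defect lies in $2\Lambda$, Proposition 4.2 gives $\phi\in bP_X$.

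For the first assertion, take a filling with $p$ onto and write a defect as $\sum\delta_j$ modulo $2\Lambda$. Multiplying by the fillings $W_{\delta_j}*W_{\delta_j}$ makes the defect even. So $\phi$ times a product of the $\tau_{\delta_j}^2$ lies in $bP_X\subset I$.

For the second assertion, the product of the $W_{\delta_j}*W_{\delta_j}$ has even defect. Multiply it by fourth powers of elementary fillings until $p$ is onto. The defect stays even, and by Lemma 4.3 the mapping class changes by an element of $bP_X$. ∎

## 5. Generating the isometry group

The argument of this section adapts Eichler's transitivity criterion and ideas of Ebeling and Janssen. It allows $\Lambda$ to be degenerate.

Lift $M\to K$ to $\Lambda$. The lift preserves $\lambda$ and $q$, and it is injective because $M$ is nondegenerate. Thus $U\perp U'\subset M\subset\Lambda$. Products of the $T_\delta$ with $\delta\in M$ fix $M^\perp$, so they are determined by their action on $M$. Hence (V2) gives
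$$e+f\in\tilde\Delta,\qquad G_0:=\mathrm{Aut}^+(U\perp U')\subset G,$$
where $G_0$ acts trivially on the orthogonal complement of $U\perp U'$.

**Lemma 5.1.** *Every vector of $N$ can be moved into $U^\perp$ by $G_0$.*

*Proof.* It suffices to move a primitive $v\in U\perp U'$ into $U'$.

For $n$ even, identify $(U\perp U',q)$ with $(M_2(\mathbb Z),\det)$, so that $U'$ is the diagonal matrices. Use Smith normal form under $SL_2(\mathbb Z)\times SL_2(\mathbb Z)$. This group has spinor norm one because $SL_2(\mathbb R)$ is connected.

For $n$ odd, choose $w\in U\perp U'$ with $\lambda(w,v)=1$. Adding a vector orthogonal to $v$ and $w$, arrange that $q(w)=0$. Then $\langle v,w\rangle$ and its complement in $U\perp U'$ have Arf invariant zero, so both are hyperbolic planes. ∎

For $a\in\Lambda\cap U^\perp$ and an integer $c$ representing $q(a)$, the Eichler transformation
$$E(e,a):x\mapsto x+\lambda(x,e)a-\epsilon\lambda(x,a)e-\epsilon c\,\lambda(x,e)e$$
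is an isometry. For $n$ odd, changing $c$ composes it with an even power of $T_e$, which lies in $G_0$. Up to this choice, $E(e,a)E(e,a')=E(e,a+a')$. Define $E(f,a)$ in the same way.

**Lemma 5.2.** *All $E(e,a)$ and $E(f,a)$ lie in $G$.*

*Proof.* Let $A$ be the group of $a\in\Lambda\cap U^\perp$ with $E(e,a)\in G$. It contains $U'$. So $\Lambda_1=U\oplus A$ is invariant under $G_0$. It is also invariant under every $g\in G$ that fixes $U$ pointwise, because $gE(e,a)g^{-1}=E(e,ga)$. By Lemma 5.1, each $T_\delta$ is conjugate under $G_0$ to such an element. So $\Lambda_1$ is $G$-invariant.

It contains $\delta_0=e+f$, so it maps onto $K$ by (V1). For $z\in\ker(\Lambda\to K)$, it contains $f-T_{\delta_0+z}f=\delta_0+z$. Hence $\Lambda_1=\Lambda$. The same argument applies to $E(f,a)$. ∎

**Proposition 5.3.** *If $n$ is odd, $\mathcal V(\Lambda)=G$. If $n$ is even, $\mathcal V(\Lambda)=G\cup G\rho$, where $\rho$ is the reflection in $e-f$.*

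*Proof.* We show that $\mathcal V(\Lambda')\subset G\cdot\mathrm{Aut}(U\perp U')$ for every direct summand $\Lambda'$ of the group $\Lambda$ containing $U\perp U'$. We induct on the rank. If $\Lambda'=U\perp U'$, then $\mathcal V(\Lambda')=\mathrm{Aut}(U\perp U')$.

Otherwise choose a surjection $\Lambda'\to\mathbb Z$ vanishing on $U\perp U'$. It has the form $\lambda(w,-)$ for some $w\in N$. Let $g\in\mathcal V(\Lambda')$ and put $w'=gw$. Then
$$w'-w\in\Lambda',\qquad q(w')=q(w),\qquad\lambda(w,\Lambda')=\lambda(w',\Lambda')=\mathbb Z.\tag8$$

We claim that any two vectors satisfying (8) lie in one orbit of $G\cap\mathcal V(\Lambda')$. Moving either vector by this group preserves (8). First move $w$ into $U^\perp$. Then choose $a\in\Lambda'\cap U^\perp$ with $\lambda(w,a)=-\epsilon$, so that $E(f,a)w=w+f$. Do the same for $w'$. We may thus assume
$$w=f+w_0+ke,\qquad w'=f+w_0'+k'e,\qquad w_0,w_0'\in U^\perp.$$
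Now $E(e,w_0'-w_0)$ sends $w$ to $f+w_0'+k''e$ for some $k''$. Comparing values of $q$ gives $k''\equiv k'\pmod{1-\epsilon}$. For $n$ odd we adjust $c$ to get equality. This proves the claim.

So, after multiplying $g$ on the left by an element of $G\cap\mathcal V(\Lambda')$, we may assume that $g$ fixes the original $w$. Then $\lambda(w,gx-x)=0$ for all $x$. Thus $g\in\mathcal V(\Lambda'\cap w^\perp)$, and induction applies. ∎

## 6. Proofs of Theorem A and Corollary C

Isotopy extension gives $\mathrm{Mon}\subset\mathrm{Amb}$. The next argument appears in [Ch] for $\mathbb P^4$.

**Lemma 6.1.** $\mathrm{Amb}\subset\mathrm{Fill}$.

*Proof.* The track of the isotopy embeds $X_\phi$ in $S^1\times Y$ as an oriented submanifold of codimension two. It is the transverse zero set of a section of a complex line bundle, extending $(\mathcal L,s)$ on $1\times Y$. Since $H^2(S^1\times Y,Y)=H^1(Y)=0$, this line bundle is isomorphic, relative to $Y$, to the pullback of $\mathcal L$. Extend the section transversally over $D^2\times Y$. The component of the zero set containing $X_\phi$ is a filling. ∎

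The next proof is a higher-dimensional form of Hirose's Hopf band construction [Hi].

**Lemma 6.2.** *For $n$ even, $\mathrm{Amb}$ contains an element of spinor norm $-1$.*

*Proof.* Smooth members of $|\mathcal L|$ are ambient isotopic. So we may assume that $X$ meets a ball $B\subset Y$ in a Milnor fibre of $U_{12}$. Up to isotopy, this fibre is obtained by pushing a page $F\subset\partial B=S^{2n+1}$ of the Milnor open book into $B$ [Mi, §5].

Represent $v=e-f$ by an embedded sphere in $F$, with tubular neighbourhood $Q\subset F$. The two push-offs of this sphere from $F$ have opposite linking numbers with it, because $n$ is even. These numbers differ by $v\cdot v=\pm2$, so they are $1$ and $-1$. Hence $S^{2n+1}$ cut along $Q$ is a simply connected relative $h$-cobordism. So $Q$ is a page of an open book, and the monodromy $\psi$ of this open book sends $v$ to $-v$. Let $\Psi_t$, $0\le t\le1$, be an isotopy of $S^{2n+1}$ that turns its pages once, fixes $\partial Q$ and is a rigid rotation near $\partial Q$.

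Push $Q$ further into $B$ than the rest of $F$. Then $X$ meets a shell $S^{2n+1}\times[r_0,r_2]$ in
$$Q\times r_1\ \cup\ \partial Q\times[r_1,r_2],$$
with the corner rounded. Let $\beta$ be a bump function supported in $(r_0,r_2)$ and equal to $1$ near $r_1$. At time one, the isotopy $(y,r)\mapsto(\Psi_{t\beta(r)}y,r)$ preserves $X$ and induces $\psi$, extended by the identity. On $H_n(X)$ the image of $\psi_*-1$ lies in $\mathbb Zv$, so $\psi_*$ is the reflection in $v$. Finally, $\lambda(v,v)=-2$. ∎

**Proof of Theorem A.** Let $\phi\in\mathrm{Fill}$ and choose $(\phi,g)\in\mathcal F$.

If $g\in G$, there is $\psi\in\mathrm{Mon}$ with $(\psi,g)\in\mathcal F$. Then $\phi\psi^{-1}\in I\subset\mathrm{Mon}$ by Proposition 4.4. By Proposition 5.3 and Lemma 6.1, this proves the theorem for $n$ odd.

Let $n$ be even and $g\in G\rho$. The inclusion $X\to Y$ extends over $X_\phi$, so $\phi$ acts trivially on $H_n(X)/\partial K$. By the hard Lefschetz theorem, $\partial K\otimes\mathbb R$ is nondegenerate. So $\mathrm{sp}(\phi)$ can be computed on this subspace. By (5), $\phi$ acts there as a product of reflections in positive vectors and one reflection in a negative vector. Thus $\mathrm{sp}(\phi)=-1$.

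Dehn twists in vanishing cycles have spinor norm one, so $\mathrm{Mon}=\mathrm{Fill}\cap\ker\mathrm{sp}$. Lemmas 6.1 and 6.2 now show that $\mathrm{Amb}=\mathrm{Fill}$ and that the index is two. ∎

From now on $Y=\mathbb P^{n+1}$, with hyperplane class $h$.

**Proof of Corollary C.** By [Ha], we need only treat $n\not\equiv3\pmod4$. Then $X$ has no rational cohomology in degrees $3$ mod $4$, so $[X,O]$ is finite. Hence there are finitely many homotopy classes of structures on $X$ with $\ell^*h=\pm h$. Since $H^2(X)=\mathbb Zh$, the group $\Gamma$ permutes them. The stabiliser $\Gamma'$ of the canonical structure therefore has finite index.

For each $\phi\in\Gamma'$, choose a structure on $X_\phi$ extending the canonical one on $X$. The bordism group of closed $(2n+1)$-manifolds with structure is finitely generated and is rationally $H_{2n+1}(Y;\mathbb Q)=0$. So it is finite.

If $X_\phi$ and $X_\psi$ are bordant, glue $X\times D^2$ to the two boundary components of a bordism, as in the product construction. The result is a filling of $\psi^{-1}\phi$. Thus $\Gamma'$ meets only finitely many cosets of Fill. Apply Theorem A. ∎

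## 7. Proof of Theorem B(i)

Let $n$ be odd. The sequence of the pair $(Y,X)$ gives $K=\pi_n(X)\cong H\oplus\mathbb Z/d$, where $H=H_n(X)$. The torsion is generated by the image of a generator of $H_{n+1}(Y)$. The refinement $q$ is given by Lemma 3.1. Take
$$\Lambda=H\oplus\mathbb Zr,\qquad N=H\perp\langle r,r^*\rangle,\qquad\lambda(r^*,r)=1,\qquad q(r^*)=0,$$
where $r$ maps to that torsion generator. Then $\Lambda=r^\perp$, and $\mathcal V(\Lambda)$ is the stabiliser of $r$. By (5), Mon maps to $\mathrm{Aut}(\pi_nX,\lambda,q)$.

### Surjectivity

An element of $\mathrm{Aut}(\pi_nX,\lambda,q)$ lifts to an isometry $\gamma$ of $\Lambda$ fixing $r$. The module $\gamma(H)^\perp\subset N$ is unimodular of rank two, contains $r$, and has Arf invariant zero. So it contains $r'$ with $\lambda(r',r)=1$ and $q(r')=0$. Extend $\gamma$ by $r^*\mapsto r'$. The extension lies in $G$ by Proposition 5.3. By (5), the given automorphism is induced by a monodromy.

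### The kernel

Let $J=\{g:(1,g)\in\mathcal F\}$. It suffices to show that $J$ contains every $g\in\mathcal V(\Lambda)$ acting trivially on $K$. Indeed, if $\phi\in\mathrm{Mon}$ acts trivially on $K$, we then get $(\phi,1)\in\mathcal F$, and so $\phi\in bP_X$.

Since $\tau_{\delta\pm dr}=\tau_\delta$, the group $J$ contains
$$\theta_\delta=T_{\delta+dr}T_\delta^{-1}\qquad\text{and}\qquad T_{\delta+dr}T_{\delta-dr}T_\delta^{-2}=T_r^{2d^2}.$$
The element $\theta_\delta$ is the identity modulo $d$, and it acts on $\Lambda$ by $x\mapsto x-d\lambda(x,\delta)r$.

The vanishing cycles span the unimodular lattice $H$. So if $g$ acts trivially on $K$, we can multiply it by powers of the $\theta_\delta$ to make it trivial on $\Lambda$. It is then a power $T_r^m$, and
$$m\equiv\lambda(r^*,r^*-gr^*)\pmod d.\tag9$$
If $d$ is odd, then $q(r)=q(dr)=0$. In that case $m$ must be even, since $T_r^m$ preserves $q(r^*)$.

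It remains to find $T_r^{m_0}\in J$ with $m_0\equiv\pm1\pmod d$. For then $\gcd(m_0,2d^2)$ is $1$ if $d$ is even and divides $2$ if $d$ is odd, so $J$ contains all the required powers.

Let $\tilde Y\subset Y\times\mathbb P^1$ be the total space of a Lefschetz pencil through $X$. The projection $\ell:\tilde Y\to Y$ has degree one. Let $W$ be the complement of the interior of a tubular neighbourhood $X\times D^2$ of the fibre $X$. Homotope $\ell$ so that on $X\times D^2$ it is the projection to $X$. Then $W$ is a reduced filling of the identity. Choose a marking. Its isometry $g$ lies in $J$, and it acts trivially on $K$ by (5).

Let $\chi\in\mathrm{Hom}(K,\mathbb Z/d)=H^{n+1}(Y,X;\mathbb Z/d)$ be the reduction of $\lambda(r^*,-)$. Its image in $H^{n+1}(Y;\mathbb Z/d)$ is $\pm h^{(n+1)/2}$. Put
$$\omega=\ell^*\chi\in H^{n+1}(\tilde Y,X\times D^2;\mathbb Z/d)=H^{n+1}(W,\partial W;\mathbb Z/d),$$
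and let $z\in H_{n+1}(W;\mathbb Z/d)$ be its Poincaré dual. For $a\in V$ we have $z\cdot a=\pm\chi(\bar pa)$. By (4), the image of $z$ in $V/dV$ is $\pm\sigma r^*$. Therefore, modulo $d$,
$$\lambda(r^*,r^*-gr^*)=\chi(\bar p\sigma r^*)=\pm\langle\omega^2,[W]\rangle=\pm\langle \ell^*h^{n+1},[\tilde Y]\rangle=\pm1.$$
By (9), this gives the required $m_0$.

### Nontriviality of $bP_X$

Let $n\equiv1\pmod4$ and $d\equiv\pm1\pmod8$. The variety $\tilde Y$ is a divisor of bidegree $(d,1)$. By Hirzebruch's formula, its signature is the coefficient of $t^{n+1}$ in $(\cosh x/\cosh dx)^2$, where $t=\tanh x$.

The quotient $\cosh dx/\cosh x$ is an integral polynomial $1+\frac{d^2-1}8y+\cdots$ in $y=4t^2/(1-t^2)$. So it is congruent to $1$ modulo $8$ in $\mathbb Z[[t]]$. Hence the signature of $\tilde Y$ is divisible by $16$.

The manifolds $X\times D^2$ and $W$ are spin, because $n+2-d$ is even. Their union $\tilde Y$ is not spin, because $c_1$ is odd on an exceptional line. So they induce the two different spin structures on $X\times S^1$.

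Let $P$ be parallelisable of signature $8$, with homotopy sphere boundary. If $bP_X=1$, the spin manifold $(X\times D^2)\natural P$ has boundary $X\times S^1$. Glue on whichever of $X\times D^2$ and $W$ has the matching spin structure. The result is a closed spin manifold of dimension $4$ mod $8$ whose signature is $8$ mod $16$. This contradicts Ochanine's theorem [Oc] that such signatures are divisible by $16$. ∎

## 8. Proof of Theorem B(ii)

Let $n$ be even. Then $K\subset H_n(X)$ is the orthogonal complement of the primitive class dual to $h^{n/2}$, which has square $d$. So $K$ is free and $K^\vee/K\cong\mathbb Z/d$. The radical of $K/2K$ is trivial for $d$ odd and has order two for $d$ even. Take $\Lambda=K$.

Suppose $(\phi,g)\in\mathcal F$ and $\phi$ acts trivially on homology. Then $g$ fixes both $K$ and $K^\perp$, so $g=1$. By Proposition 4.4, the kernel of $\mathrm{Mon}\to\mathrm{Aut}\,H_n(X)$ is the group $I$ of §4. The same proposition shows that $\delta\mapsto\tau_\delta^2$ defines a surjection
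$$K/2K\to I/bP_X.\tag{10}$$

For $n=6$ we saw that $\tau_\delta^2=1$, so $I=1$. Assume now that $n\ne6$. We have $|bP_{2n+2}|\le2$ by [KM]. Since $\pi_{n+1}(Y)=0$, the function $\alpha$ is defined on all of $\pi_{n+1}(W)$ for every reduced filling $W$.

**Lemma 8.1.** *The function $\alpha$ vanishes on the image of $\pi_{n+1}(X)$.*

*Proof.* On this image, $\alpha$ is additive. It can be computed in a neighbourhood $X\times\mathbb R^2$ of a pushed-in fibre, so it does not depend on $W$.

Suppose $d$ is odd. Choose $W$ so that $W\to Y$ is $(n+1)$-connected. Then $\pi_{n+1}(X)\to\pi_{n+1}(W)$ factors as
$$\pi_{n+1}(X)\cong\pi_{n+2}(Y,X)\to H_{n+2}(Y,X)\to H_{n+2}(Y,W)\cong\pi_{n+1}(W).$$
Since $H_{n+2}(Y,X)=\mathbb Z/d$ has odd order, $\alpha$ vanishes on the image.

Suppose $d$ is even. The bundle $TX$ pulls back trivially along any map $S^{n+1}\to X$. By Hirsch's theorem, the map is homotopic to a self-transverse immersion $j$ with trivial normal bundle. Since $n\ge4$, there are no triple points. The double points form a closed surface $D$ with a double cover. Let $\eta$ be the associated real line bundle on $D$.

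Let $\xi$ be an oriented plane bundle on $X$. A generic section of the trivial bundle $j^*\xi$ lifts $j$ to an immersion into the total space of $\xi$, again with trivial normal bundle. The double points of the lift are the zeros of a section of $\xi|_D\otimes\eta$, namely the difference of the values on the two sheets. Their number modulo $2$ is
$$\langle w_2(\xi)+w_1(\eta)^2,[D]\rangle.$$
As $d$ is even, this number is the same for $\xi=\mathbb R^2$ and for $\xi=\mathcal L|_X$. In the first case it is $\alpha(j)$. In the second case the total space is a tubular neighbourhood of $X$ in $Y$, and the sphere is null-homotopic in $Y$. The homotopy invariance explained in §4, applied in $Y$, shows that the number is zero. ∎

**Lemma 8.2.** *The kernel of (10) is contained in the radical of $K/2K$.*

*Proof.* Suppose $\prod\tau_{\delta_j}^2\in bP_X$. Appending some $\tau_\delta^4$ if necessary, we may assume that the product is trivial. The corresponding product $W$ of the fillings $W_{\delta_j}*W_{\delta_j}$ has boundary $X\times S^1$ and defect $k=\sum\delta_j$.

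Since $K$ contains $U$, it is generated by vectors $b$ with $q(b)=0$. It suffices to show that $\lambda(b,k)$ is even for each of them. Represent $b$ by an embedded sphere $S^n\subset X$. Its normal bundle is stably trivial with Euler number zero, so it is trivial. The submanifold $S^n\times S^1\subset\partial W$ has intersection number $\pm\lambda(b,pa)$ with each $a\in V$. So it represents $\pm\sigma b$.

Push this submanifold into the interior and choose a normal framing $\nu_0,\dots,\nu_n$. The circle $\mathrm{pt}\times S^1$ bounds an embedded disc that leaves $S^n\times S^1$ along $\nu_0$ and is otherwise disjoint from it. The fields $\nu_1,\dots,\nu_n$ extend to independent normal fields on the disc, because the space of $n$-frames in $\mathbb R^{2n}$ is simply connected. Do ambient surgery along the complementary $n$-plane bundle. This gives an embedded $S^{n+1}$, homologous to $S^n\times S^1$, with $n$ independent normal fields. Its normal bundle is therefore trivial.

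This sphere differs from $\pm\hat\sigma b$ by an element of the image of $\pi_{n+1}(X)$. By Lemma 8.1, $\lambda(b,k)\equiv\alpha(\hat\sigma b)=0\pmod 2$. ∎

This completes the case of even $d$.

Let $d$ be odd. Then (10) is an isomorphism, and it remains to show that $bP_X=1$. The form on $K/2K$ is alternating and nondegenerate, so $K$ has even rank. Hence the Euler characteristic $n+1+\operatorname{rank}K$ of $X$ is odd.

Let $F_1\to D^2$ be the normal map of Kervaire invariant one from a punctured torus. By Sullivan's product formula [Br, III.5], taking the product with $X$ multiplies the Kervaire invariant by the Euler characteristic. So $X\times F_1\to X\times D^2$ has Kervaire invariant one.

Take its boundary connected sum with the normal map $P\to D^{2n+2}$ from the Kervaire plumbing. The result is a homotopy equivalence on the boundary and has zero surgery obstruction. So $(X\times S^1)\#\partial P$ bounds a manifold into which the fibre $X$ includes as a homotopy equivalence. By Lemma 4.1, $bP_X=1$.

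Thus $I\cong K/2K$. In particular $\tau_\delta^2\ne1$ and $\tau_\delta^4=1$. ∎
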